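\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Reconstruction from boundary measurements for conductivities\\ with bounded measurable stratification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We reconstruct from the Dirichlet-to-Neumann map, in dimension $n\geq3$, conductivities of the form $a(x_3,\dots,x_n)c(x)$, where $c$ is Lipschitz and $a$ is only bounded, measurable and bounded away from zero. The stratified factor may be anisotropic. In a general Lipschitz domain it is taken as known. In a cylinder it is recovered too, and lateral measurements suffice. Such conductivities need not have any fractional derivative. The method writes the constant potential as a sum of exponentially growing solutions by solving a linear least squares problem. It gives the conductivity directly, together with a logarithmic stability estimate which depends on the stratification only through its ellipticity. The appendix treats the recovery at the boundary.
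\end{abstract}

\noindent\textbf{Mathematics Subject Classification} 35R30

\noindent\textbf{Keywords} Inverse conductivity problem, Dirichlet-to-Neumann map, Calder\'on problem, Stratified media, Carleman estimate

\tableofcontents

\section{Introduction}

Consider a body occupying a bounded Lipschitz domain $\Omega\subset\R^n$, with a real, symmetric, bounded and uniformly elliptic conductivity $\sigma$. If a voltage $f$ is applied on a part $\Sigma$ of $\partial\Omega$ and the rest is insulated, the potential $u\in H^1(\Omega)$ solves
\begin{equation}\label{eq:cond}
\divergence(\sigma\nabla u)=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\Sigma,\qquad \nu\cdot\sigma\nabla u=0\ \text{ on }\partial\Omega\setminus\Sigma .
\end{equation}
Let $H^{1/2}(\Sigma)$ be the space of traces of $H^1(\Omega)$, with the quotient norm. The Dirichlet-to-Neumann map is the symmetric operator from this space to its dual given by
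\[
\langle\Lambda_\sigma f,f\rangle=\min\Big\{\int_\Omega\sigma\nabla v\cdot\nabla v\,dx:\ v\in H^1(\Omega),\ v|_\Sigma=f\Big\}.
\]
For $\Sigma=\partial\Omega$ this is the usual map, and the usual map determines the one for any smaller $\Sigma$. Calder\'on \cite{Cal} asked whether $\Lambda_\sigma$ determines a bounded scalar conductivity, and how to compute it.

In the plane, Astala and P\"aiv\"arinta \cite{AP} proved uniqueness with no further assumption. For $n\geq3$, uniqueness was proved by Kohn and Vogelius \cite{KV2} for piecewise analytic conductivities and by Sylvester and Uhlmann \cite{SU} for smooth ones. After the work of Brown \cite{Br1} and others, the Lipschitz class was reached by Haberman and Tataru \cite{HT}, under a smallness condition, and by Caro and Rogers \cite{CR} in general. Haberman \cite{Ha} and Chen, Jiang, Liu and Tao \cite{CJLT1} obtained $W^{1,n}$. Very recently Liu \cite{Liu} went below one derivative in three dimensions, and \cite{CJLT2} established uniqueness for uniformly elliptic conductivities in $W^{1,2}$, and in $W^{s,p}$ with $s-n/p>\sqrt3-1$.

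On the other hand, uniqueness is now known to fail for bounded measurable conductivities in three dimensions \cite{OA1}, and below $W^{1,2}$ \cite{Sharp}. So some assumption is needed, and one would like to know which kinds of roughness are harmless.

As for reconstruction, Nachman \cite{Na1} and Novikov \cite{No} gave procedures for conductivities with two derivatives. Garc\'ia and Zhang \cite{GZ} adapted Nachman's procedure to the classes of \cite{HT}. Caro, Garc\'ia-Ferrero and Rogers \cite{CGR} covered all Lipschitz conductivities.

Here we study the roughness found in a stratified body, where the conductivity may change arbitrarily from one layer to the next. Write $x=(z,t)\in\R^2\times\R^{n-2}$, fix a bounded Lipschitz domain $T\subset\R^{n-2}$, and put $\cC=\R^2\times T$. By a \emph{stratified background} we mean a matrix
\begin{equation}\label{eq:back}
\sigma_0(t)=\begin{pmatrix}a(t)I_2&0\\0&b(t)\end{pmatrix},\qquad M^{-1}I\leq\sigma_0(t)\leq MI,
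\end{equation}
where the scalar $a$ and the real symmetric matrix $b$ are measurable on $T$. Our conductivities are
\begin{equation}\label{eq:class}
\sigma=c\,\sigma_0,\qquad \|\log c\|_{L^\infty(\Omega)}+\operatorname{Lip}_{\overline\Omega}(\log c)\leq M,
\end{equation}
with $M$ arbitrary. The isotropic case is $b=aI$. For example, in three dimensions we allow $(1+\mathbf 1_E(x_3))c(x)$ for any measurable set $E\subset\R$. In general this function has a dense set of discontinuities and lies in no $W^{s,p}$ with $s>0$.

Earlier work on discontinuous or layered conductivities, such as \cite{Is,AHGS}, requires the interfaces to be finite in number. In inverse scattering for stratified media \cite{GR} the profile enters through a term of order zero. Conformal factors of product metrics were studied in \cite{DKSU}, and general metrics in \cite{OA2}, in both cases with smooth coefficients.

Let us explain the difficulty. The classical method multiplies two complex geometrical optics (CGO) solutions, whose large exponents cancel up to a fixed frequency, and so obtains the Fourier transform of a potential. For \eqref{eq:back} the natural leading terms are $e^{\zeta\cdot z}\phi(t)$, where $\phi$ is an eigenfunction, with eigenvalue $\zeta\cdot\zeta$, of
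\[
A=-a^{-1}\divergence_t(b\nabla_t).
\]
A large $\zeta$ and a fixed frequency force the eigenvalues to be large. With measurable coefficients we have no asymptotic description of the corresponding eigenfunctions.

We therefore never multiply two CGO solutions. Instead we fix $z_0$ and split the constant solution as
\begin{equation}\label{eq:idea}
1=w_1+\dots+w_\tau ,
\end{equation}
where $w_j$ solves the equation and is controlled by $e^{y_j\cdot(z-z_0)}$, and the $y_j$ are equally spaced on the circle of radius $\tau$. A Carleman estimate shows that such a splitting can be found from boundary data. We then continue each $w_j$ from the exterior to the fibre over $z_0$, using the planar Faddeev Green function for the direction $y_j$. The results add up to $\sqrt{c(z_0,\cdot)}$, with an error $O(\tau^{-1/4}\sqrt{\log\tau})$ in a weak norm. All that is used about $A$ is its quadratic form and the spectral theorem.

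Several ingredients are borrowed. The convexified weight is used as in \cite{KSU,CR}. The norm \eqref{eq:norm}, and the gain from averaging over directions, follow ideas of Haberman and Tataru \cite{HT}. For constant coefficients, \eqref{eq:idea} is an instance of the classical representation of solutions by exponentials \cite{Eh}. The passage of the data to a larger domain is in the spirit of \cite{Na2,GZ}.

Our result is the following.

\begin{theorem}\label{t:main}
Let $n\geq3$ and let $\sigma=c\sigma_0$ satisfy \eqref{eq:back} and \eqref{eq:class}. In each of the following cases $\sigma$ is determined by $\Lambda_\sigma$ and can be reconstructed from it.

(a) $\Omega$ is a bounded Lipschitz domain with $\overline\Omega\subset\cC$, $\Sigma=\partial\Omega$, and $\sigma_0$ is known.

(b) $\Omega=D\times T$ for a bounded Lipschitz domain $D\subset\R^2$, $\Sigma=\partial D\times T$, and neither $\sigma_0$ nor $c$ is known.

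In both cases, if $\sigma_1=c_1\sigma_0$ and $\sigma_2=c_2\sigma_0$ satisfy \eqref{eq:back} and \eqref{eq:class} and $\varepsilon=\|\Lambda_{\sigma_1}-\Lambda_{\sigma_2}\|<1/2$, then
\begin{equation}\label{eq:stab}
\|c_1-c_2\|_{L^\infty(\Omega)}\leq C|\log\varepsilon|^{-1/(2n+5)},
\end{equation}
where $C$ depends only on $\Omega$, $T$ and $M$.
\end{theorem}

\begin{remark}
Case (b) covers every uniformly elliptic scalar $\gamma$ on $D\times T$ for which $\partial_1\log\gamma$ and $\partial_2\log\gamma$ are Lipschitz: take $\sigma_0(t)=\gamma(z_*,t)I$ for a fixed $z_*\in D$. Nothing is asked of the other derivatives of $\gamma$. Case (a) with $\sigma_0=I$ gives a new proof of Lipschitz uniqueness \cite{CR} and a reconstruction different from that of \cite{CGR}. The estimate \eqref{eq:stab} is uniform over arbitrarily fine laminates.
\end{remark}

\begin{remark}
The class \eqref{eq:class} neither contains nor is contained in the $W^{1,2}$ and H\"older classes of \cite{CJLT2,Liu}. We do not settle the regularity threshold for conductivities which are rough in every direction. The product structure is essential in Lemma \ref{l:carl}, and we do not know whether Lipschitz dependence on $z$ alone would suffice.
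\end{remark}

The paper has the following plan. Section 2 transfers the data to a collar around $\Omega$. Section 3 constructs the splitting \eqref{eq:idea} and shows how to select one from the data. Section 4 contains the reconstruction formula and the proof of Theorem \ref{t:main}. The appendix recovers the boundary values, and also the background in case (b).

\section{Reduction to the Case $c\equiv1$ in a Collar}

In case (b), Lemma \ref{l:back} of the appendix recovers $\sigma(z_*,\cdot)$ for a fixed $z_*\in\partial D$. We take this matrix as the background and replace $c$ by $c/c(z_*,\cdot)$, which only changes $M$. So from now on $\sigma_0$ is known in both cases. By Lemma \ref{l:ratio}, so is $c|_\Sigma$.

Let $B_r\subset\R^2$ be the disc of radius $r$ about the origin. After a dilation we may suppose that $\overline\Omega\subset B_1\times\overline T$. Choose $\omega_0\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and define $c$ on $\cC\setminus\Omega$ by
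\begin{equation}\label{eq:ext}
\log c(x)=\omega_0(z)\inf_{x'\in\Sigma}\big(\log c(x')+M|x-x'|\big).
\end{equation}
Since $\partial\Omega\cap\cC=\Sigma$, we now have $\log c\in W^{1,\infty}(\cC)$. Moreover $c$ is known outside $\Omega$, and $c=1$ for $|z|\geq2$. We keep the notation $\sigma=c\sigma_0$. Constants denoted by $C$ or implicit in $\lesssim$ depend only on $\Omega$, $T$, $M$ and fixed cutoff functions.

Let $H=L^2(T,a\,dt)$. We write $(u,v)=\int_\cC uv\,a\,dx$, and $\|\cdot\|$ for the norm of $L^2=L^2(\R^2;H)$. Let $A\geq0$ be the self-adjoint operator on $H$ with the form $\int_Tb\nabla\phi\cdot\nabla\phi\,dt$ on $H^1(T)$. It has an orthonormal basis of eigenfunctions $\phi_m$ with eigenvalues $\lambda_m$. For $u\in L^2$ let $\hat u_m(\xi)$ be the unitary Fourier transform in $z$ of its $m$-th coefficient.

Throughout, $\Delta$ is the Laplacian in $z$ and $\nabla$ is the full gradient. The operator $L_0=-\Delta+A$ is multiplication of $\hat u_m$ by $\rho^2$, where
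\[
\rho=\rho(\xi,m)=(|\xi|^2+\lambda_m)^{1/2}.
\]
Denote its domain by $\cD$. Its form domain is $H^1(\cC)$, and $\|L_0^{1/2}u\|$ is comparable to $\|\nabla u\|$. Put
\[
Lu=L_0u-a^{-1}\sigma_0\nabla\log c\cdot\nabla u .
\]
For $u\in H^1(\cC)$ and $f\in L^2$, the product rule shows that $u\in\cD$ and $Lu=f$ if and only if
\begin{equation}\label{eq:weak}
\int_\cC\sigma\nabla u\cdot\nabla v\,dx=(f,cv)\qquad\text{for all }v\in H^1(\cC).
\end{equation}
Thus $L$ is nonnegative and self-adjoint in $L^2(\cC,ca\,dx)$, with domain $\cD$ and form domain $H^1(\cC)$.

We say that $Lu=f$ in $B_r\times T$ if $u\in H^1(B_{r'}\times T)$ for all $r'<r$ and \eqref{eq:weak} holds whenever the support of $v$ in $z$ is a compact subset of $B_r$. In that case $\omega u\in\cD$ for $\omega\in C_c^\infty(B_r)$, and $L(\omega u)=\omega f+[L,\omega]u$, where
\[
[L,\omega]u=-2\nabla_z\omega\cdot\nabla_zu-(\Delta\omega+\nabla_z\log c\cdot\nabla_z\omega)u .
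\]
Constants are solutions of $Lu=0$.

We use the data through the real sources in the collar $\{3\leq|z|\leq6\}\times T$ which produce no field outside it:
\[
\cF=\{LU:\ U\in\cD\text{ real},\ U=0\text{ for }|z|>6,\ LU=0\text{ for }|z|<3\}.
\]
By \eqref{eq:weak} and the Poincar\'e inequality, $\|U\|_{H^1}\lesssim\|LU\|$ for such $U$. Hence $f\in\cF$ determines its \emph{potential} $U$, and $\cF$ is closed in $L^2$. Fix $\chi\in C_c^\infty(B_4)$ equal to $1$ on $B_3$. Then $-\Delta\chi\in\cF$, with potential $\chi$.

\begin{lemma}\label{l:data}
A real $f\in L^2$ supported in the collar belongs to $\cF$ if and only if there is a real $U\in H^1(\cC)$, vanishing for $|z|>6$, such that
\begin{equation}\label{eq:data}
\int_{\cC\setminus\Omega}\sigma\nabla U\cdot\nabla v\,dx+\langle\Lambda_\sigma(U|_\Sigma),v|_\Sigma\rangle=(f,v)\qquad\text{for all }v\in H^1(\cC).
\end{equation}
In particular, $\cF$ is known.
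\end{lemma}

\begin{proof}
The potential of $f\in\cF$ solves \eqref{eq:cond} in $\Omega$, and $c=1$ on the collar. So \eqref{eq:weak} becomes \eqref{eq:data}. Conversely, given $U$ as in \eqref{eq:data}, replace it inside $\Omega$ by the solution of \eqref{eq:cond} with the same trace on $\Sigma$. The new function belongs to $H^1(\cC)$ and satisfies \eqref{eq:weak}.
\end{proof}

\section{Decomposition of the Constant into CGO Solutions}

In this section and the next we fix $z_0\in B_1$ and write $Z=z-z_0$. No constant depends on $z_0$. For $y\in\R^2$ with $|y|=\tau$ let $e_y(z)=e^{y\cdot Z}$. The operator $e_y^{-1}L_0e_y$ has the symbol
\[
p_y(\xi,m)=\rho^2-\tau^2-2iy\cdot\xi .
\]
For $U\in\cD$ vanishing for $|z|>8$ we put $V=U/e_y$ and
\begin{equation}\label{eq:norm}
\|U\|_y^2=\sum_m\int_{\R^2}(|p_y|+\tau)^2|\hat V_m|^2\,d\xi .
\end{equation}
We begin with a Carleman estimate, in which the background enters only through its ellipticity.

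\begin{lemma}\label{l:carl}
There is $\tau_0$ such that for $\tau\geq\tau_0$ and all $U$ as above,
\begin{equation}\label{eq:carl}
\|U\|_y\lesssim\|LU/e_y\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $s=y\cdot Z/\tau$, so that $|s|\leq9$ on the support of $U$. For a number $\mu\geq1$ to be chosen, let $\varphi(s)=-\tau s+\mu s^2/2$. If $\tau\geq18\mu$, then $\tau/2\leq|\varphi'|\leq2\tau$ for $|s|\leq9$. We have
\[
P:=e^\varphi L_0e^{-\varphi}=(L_0-\varphi'^2)+(2\varphi'\partial_s+\mu).
\]
The first term is symmetric and the second is antisymmetric. Since $A$ commutes with everything else, their commutator is $-4\mu\partial_s^2+4\mu\varphi'^2$. Apply this to each coefficient of $v=e^\varphi U$, which is a compactly supported function in $H^2(\R^2)$, and sum over $m$. We get
\[
\|Pv\|^2\geq4\mu\|\varphi'v\|^2\geq\mu\tau^2\|v\|^2 .
\]
It follows that
\[
\|L_0^{1/2}v\|^2=\re(Pv,\bar v)+\|\varphi'v\|^2\leq\|Pv\|\|v\|+4\tau^2\|v\|^2\leq5\mu^{-1}\|Pv\|^2 .
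\]
Since $e^\varphi\nabla U=\nabla v-v\nabla\varphi$, these two inequalities give
\[
\tau\|e^\varphi U\|+\|e^\varphi\nabla U\|\leq C\mu^{-1/2}\|e^\varphi L_0U\|,
\]
with $C$ independent of $\mu$. Now $|LU-L_0U|\lesssim|\nabla U|$. Fixing $\mu$ large enough, we obtain
\[
\tau\|e^\varphi U\|+\|e^\varphi L_0U\|\lesssim\|e^\varphi LU\|.
\]
For this $\mu$ the weights $e^\varphi$ and $1/e_y$ are comparable on the support of $U$. By Plancherel's theorem the left side is therefore comparable to $\|U\|_y$.
\end{proof}

Because there are only two variables $z$, the norm \eqref{eq:norm} also controls the values on each fibre.

\begin{lemma}\label{l:point}
For $\tau\geq1$ we have
\begin{equation}\label{eq:point}
\sup_z\|V(z,\cdot)\|_H\lesssim\tau^{-3/4}\|U\|_y .
\end{equation}
Moreover $\nabla V=Y_1+Y_2$, where
\begin{equation}\label{eq:grad}
\sup_z\|Y_1(z,\cdot)\|_H\lesssim\tau^{1/4}\|U\|_y,\qquad\|Y_2\|\lesssim\tau^{-1}\|U\|_y .
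\end{equation}
\end{lemma}

\begin{proof}
We may take $y=(\tau,0)$. For $h>0$, scaling shows that $\int_\R(|\xi_2^2-s|+h)^{-2}d\xi_2\lesssim h^{-3/2}$ uniformly in $s\in\R$. Take $s=\tau^2-\lambda_m-\xi_1^2$ and $h=\tau|\xi_1|+\tau$. Then, uniformly in $m$,
\[
\int_{\R^2}\frac{d\xi}{(|p_y|+\tau)^2}\lesssim\int_\R\frac{d\xi_1}{(\tau|\xi_1|+\tau)^{3/2}}\lesssim\tau^{-3/2}.
\]
Apply Fourier inversion and the Cauchy--Schwarz inequality to each coefficient of $V$, and sum over $m$. This proves \eqref{eq:point}.

Let $Y_1$ be the gradient of the part of $V$ with $\rho\leq2\tau$, and $Y_2$ the gradient of the rest. On each fibre $\|\nabla_t\phi\|_H$ is comparable to $\|A^{1/2}\phi\|_H$. So the same argument, with an extra factor $\rho\leq2\tau$, bounds $Y_1$. For $\rho>2\tau$ we have $|p_y|\geq3\rho^2/4\geq\tau\rho$, which bounds $Y_2$.
\end{proof}

By duality we can now solve the equation efficiently for sources concentrated near one fibre. For functions on $B_7\times T$ write
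\[
N_y(w)=\tau\|w/e_y\|_{L^2(B_7\times T)}+\|\nabla w/e_y\|_{L^2(B_7\times T)} .
\]

\begin{lemma}\label{l:solve}
Let $\tau\geq\tau_0$ and let $f\in L^2(B_8\times T)$ be real. There is a real solution of $Lg=f$ in $B_8\times T$ with
\[
N_y(g)\lesssim\tau^{1/4}\int_{B_8}\|(f/e_y)(z,\cdot)\|_H\,dz+\tau^{-1}\|f/e_y\|.
\]
\end{lemma}

\begin{proof}
Call the integral on the right $I$. Let $U\in\cD$ be real, with compact support in $B_8$ in the variable $z$. By \eqref{eq:point} and \eqref{eq:carl} for the vector $-y$,
\[
|(f,cU)|\lesssim I\sup_z\|(e_yU)(z,\cdot)\|_H\lesssim\tau^{-3/4}I\,\|e_yLU\|.
\]
The Hahn--Banach theorem gives a real $g$ with $\|g/e_y\|\lesssim\tau^{-3/4}I$ and $(g,cLU)=(f,cU)$ for all these $U$.

If $\omega\in C_c^\infty(B_8)$ and $U\in\cD$ is arbitrary, then
\[
(\omega g,cLU)=(f,c\omega U)-(g,c[L,\omega]U),
\]
which is a bounded functional of $U$ in the norm of $H^1(\cC)$. As $L$ is self-adjoint with form domain $H^1(\cC)$, this means that $\omega g\in H^1(\cC)$. By density, $Lg=f$ in $B_8\times T$.

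Finally take $\omega=1$ on $B_7$ and test the equation with $\omega^2g/e_y^2$. This gives the Caccioppoli inequality $\|\omega\nabla g/e_y\|\lesssim\tau\|g/e_y\|+\tau^{-1}\|f/e_y\|$, and the lemma follows.
\end{proof}

From now on $\tau\geq\tau_0$ is an integer divisible by $8$, and
\[
y_j=\tau\big(\cos(2\pi j/\tau),\sin(2\pi j/\tau)\big),\qquad e_j=e_{y_j},\qquad j\in\mathbb Z/\tau\mathbb Z .
\]
Since $|y_{j+1}-y_j|\leq2\pi$, consecutive weights are comparable on $B_8$. This is what allows us to pass from one direction to any other.

\begin{proposition}\label{p:dec}
There are real solutions $w_1,\dots,w_\tau$ of $Lw=0$ in $B_8\times T$ such that
\[
\sum_jw_j=1,\qquad N_{y_j}(w_j)\lesssim\tau^{1/4}.
\]
\end{proposition}

\begin{proof}
Choose $\alpha\in C^\infty(\R)$ with $0\leq\alpha\leq1$, $\alpha(s)+\alpha(-s)=1$, and $\alpha(s)=0$ for $s\leq-1$. The four functions $\alpha(\pm\tau Z_1)\alpha(\pm\tau Z_2)$ form a partition of unity $\chi_1,\dots,\chi_4$, with one member for each quadrant about $z_0$. Let $y_{j(k)}$ be the vector which points along the diagonal of the $k$-th quadrant. Then
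\begin{equation}\label{eq:sector}
y_{j(k)}\cdot Z\geq\tau|Z|/2-C\qquad\text{on }\supp\chi_k .
\end{equation}
Hence $N_{y_{j(k)}}(\chi_k)\lesssim1$. Define
\[
F_{kl}=\chi_lL\chi_k-\chi_kL\chi_l .
\]
These functions satisfy $F_{lk}=-F_{kl}$ and $|F_{kl}|\lesssim\tau^2$, and $F_{kl}$ is supported in $\supp\chi_k\cap\supp\chi_l$. Since $L1=0$, we also have $\sum_lF_{kl}=L\chi_k$.

For $k\neq l$ choose a shortest arc $I_{kl}=I_{lk}$ of indices joining $j(k)$ to $j(l)$. We claim that
\begin{equation}\label{eq:arc}
|F_{kl}/e_j|\lesssim\tau^2e^{-\tau|Z|/2}\qquad\text{for all }j\in I_{kl}.
\end{equation}
If the quadrants are opposite, this holds because $|Z|\leq2/\tau$ on the support of $F_{kl}$. If they are adjacent, then $y_j=\theta y_{j(k)}+\theta'y_{j(l)}$ with $\theta,\theta'\geq0$ and $1\leq\theta+\theta'\leq\sqrt2$, and \eqref{eq:arc} follows from \eqref{eq:sector}.

The right side of \eqref{eq:arc} has norm $O(1)$ in $L^1(\R^2)$ and $O(\tau)$ in $L^2(\R^2)$. So for $k<l$ and $j\in I_{kl}$, Lemma \ref{l:solve} provides $g_{kl}^j$ with
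\[
Lg_{kl}^j=F_{kl}\ \text{ in }B_8\times T,\qquad N_{y_j}(g_{kl}^j)\lesssim\tau^{1/4}.
\]
Put $g_{lk}^j=-g_{kl}^j$. Then
\[
1=\sum_{k=1}^4\Big(\chi_k-\sum_{l\neq k}g_{kl}^{j(k)}\Big)+\sum_{k<l}\big(g_{kl}^{j(k)}-g_{kl}^{j(l)}\big).
\]
The $k$-th term of the first sum solves $Lw=0$, and its $N_{y_{j(k)}}$ norm is $O(\tau^{1/4})$. Each term of the second sum telescopes along $I_{kl}$ into differences $g_{kl}^j-g_{kl}^{j\pm1}$. These also solve $Lw=0$, and their $N_{y_j}$ norms are $O(\tau^{1/4})$ because consecutive weights are comparable. Let $w_j$ be the sum of all the terms assigned to the index $j$. There are at most seven of them.
\end{proof}

The proof just given uses the unknown $c$. However, the property we need can be expressed in terms of the data. Call $\mathbf f=(f_1,\dots,f_\tau)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
f_j\in\cF\ \text{ for all }j,\qquad\sum_jf_j=-\Delta\chi ,
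\end{equation}
and put
\[
J(\mathbf f)=\sum_j\|f_j/e_j\|^2 .
\]

\begin{theorem}\label{t:ls}
The functional $J$ has a unique admissible minimizer $\mathbf f^*$. It is determined by $\Lambda_\sigma$, and $J(\mathbf f^*)\lesssim\tau^{3/2}$.
\end{theorem}

\begin{proof}
With $w_j$ as in Proposition \ref{p:dec}, the functions
\begin{equation}\label{eq:fj}
f_j=L(\chi w_j)=-2\nabla_z\chi\cdot\nabla_zw_j-w_j\Delta\chi
\end{equation}
form an admissible family with $\|f_j/e_j\|\lesssim\tau^{1/4}$. Thus the admissible families are a nonempty closed affine subspace of the Hilbert space of $\tau$-tuples on the collar with norm $J^{1/2}$. This subspace is known by Lemma \ref{l:data}, and $\mathbf f^*$ is the orthogonal projection of the origin onto it.
\end{proof}

\section{Reconstruction of the Conductivity}

Identify $\R^2$ with $\mathbb C$, so that $y\cdot Z=\re(\bar yZ)$. Let $E_1(w)=\int_w^\infty e^{-s}s^{-1}ds$ be the exponential integral. Since $E_1(w)+\log w$ is entire, $(2\pi)^{-1}\re E_1$ is a single-valued fundamental solution of $-\Delta$. Up to a rotation and a dilation, it is Faddeev's Green function in the plane.

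\begin{theorem}\label{t:rec}
Let $\mathbf f^*$ be the minimizer of Theorem \ref{t:ls} for the point $z_0$, and define
\begin{equation}\label{eq:formula}
m_\tau(z_0,t)=\frac1{2\pi}\sum_{j=1}^\tau\int_{3\leq|z|\leq6}f_j^*(z,t)\,\re E_1\big(\bar y_j(z-z_0)\big)\,dz .
\end{equation}
Then for every real $\psi\in H^1(T)$,
\[
\Big|\int_T\big(m_\tau(z_0,t)-\sqrt{c(z_0,t)}\big)\psi(t)\,a(t)\,dt\Big|\lesssim\tau^{-1/4}\sqrt{\log\tau}\;\|\psi\|_{H^1(T)} .
\]
\end{theorem}

We first prepare the Green function. Let $\eta\geq0$ be smooth and radial, with support in the unit disc and integral one. Put $G=\eta*(2\pi)^{-1}\re E_1$. Then $-\Delta G=\eta$, and the mean value property gives $G=(2\pi)^{-1}\re E_1$ for $|w|\geq1$. The functions $G_j(z)=G(\bar y_jZ)$ all solve the same equation,
\begin{equation}\label{eq:Gj}
-\Delta G_j=\eta_\tau:=\tau^2\eta(\tau Z).
\end{equation}

We recall that $e^wE_1(w)=w^{-1}+O(|w|^{-2})$ as $|w|\to\infty$, uniformly for $|\arg w|\leq\pi$ (see \cite{Ol}). Since $(e^wE_1)'=e^wE_1-w^{-1}$, the derivative of the remainder is also $O(|w|^{-2})$. Let $\beta\in C_c^\infty(B_2)$ be radial and equal to $1$ on $B_1$, and let $y_j^\perp=iy_j$, so that $\im(\bar y_jZ)=y_j^\perp\cdot Z$. It follows that
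\begin{equation}\label{eq:asym}
e_jG_j=\re\Big(\frac{y_j}\tau\,e^{-iy_j^\perp\cdot Z}h\Big)+r_j,\qquad h=\frac{1-\beta(\tau Z)}{2\pi\tau Z},
\end{equation}
where $h$ does not depend on $j$, and
\begin{equation}\label{eq:rem}
|h|\lesssim(1+\tau|Z|)^{-1},\qquad|r_j|+\tau^{-1}|\nabla r_j|+\tau^{-1}|\nabla h|\lesssim(1+\tau|Z|)^{-2}.
\end{equation}

The gain in the error term comes from the next elementary inequality.

\begin{lemma}\label{l:avg}
Let $q_j(\xi,m)=p_{y_j}(\xi+y_j^\perp,m)$. Then, for all $\xi$ and $m$,
\[
\sum_{j=1}^\tau\frac{\rho^2}{(|q_j|+\tau)^2}\leq33 .
\]
\end{lemma}

\begin{proof}
A computation gives $q_j=\rho^2-2i\bar y_j\xi$, with the product taken in $\mathbb C$. If $\rho\geq4\tau$ or $\xi=0$, then $|q_j|\geq\rho^2/2$, and each term is at most $1/(2\tau)$.

Otherwise let $\vartheta_j\in[0,\pi]$ be the angle between $2i\bar y_j\xi$ and the positive real axis. The distance from $\rho^2$ to the ray through $2i\bar y_j\xi$ is at least $\rho^2\vartheta_j/\pi$, hence so is $|q_j|$. The points $2i\bar y_j\xi$ are equally spaced on a circle, so each interval $[2\pi l/\tau,2\pi(l+1)/\tau)$ contains $\vartheta_j$ for at most two indices $j$. The sum is therefore at most
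\[
2\sum_{l\geq0}\frac{\rho^2}{(2l\rho^2/\tau+\tau)^2}\leq\frac{2\rho^2}{\tau^2}+2\int_0^\infty\frac{\rho^2\,dl}{(2l\rho^2/\tau+\tau)^2}\leq32+1.\qedhere
\]
\end{proof}

\begin{proposition}\label{p:err}
For every admissible family $\mathbf f$ and every real $\psi\in H^1(T)$,
\[
\Big|\sum_j(f_j,G_j\psi)-\int_T\sqrt{c(z_0,t)}\,\psi\,a\,dt\Big|\lesssim\frac{\sqrt{\log\tau}}\tau\big(1+J(\mathbf f)^{1/2}\big)\|\psi\|_{H^1(T)} .
\]
\end{proposition}

\begin{proof}
Normalize $\|\psi\|_{H^1(T)}=1$, and let $U_j$ be the potential of $f_j$. By uniqueness of potentials and by Lemma \ref{l:carl},
\begin{equation}\label{eq:Uj}
\sum_jU_j=\chi,\qquad\sum_j\|U_j\|_{y_j}^2\lesssim J(\mathbf f).
\end{equation}
All the integrals below are over $B_6\times T$. Introduce the real vector field
\[
F=\sigma\nabla(\psi/\sqrt c)=\sigma_0\big(\sqrt c\,\nabla\psi-\psi\nabla\sqrt c\big).
\]
It is independent of $j$ and $\tau$, its $z$ component is $-a\psi\nabla_z\sqrt c$, and $\sup_z\|F(z,\cdot)\|_H\lesssim1$.

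We use \eqref{eq:weak} with $v=G_j\psi/\sqrt c$, cut off outside the support of $U_j$. Since $c=1$ on the support of $f_j$,
\begin{align*}
(f_j,G_j\psi)&=\int a\psi\sqrt c\,\nabla_zU_j\cdot\nabla_zG_j\,dx+\int G_jF\cdot\nabla U_j\,dx\\
&=\int a\psi\,\nabla_z(\sqrt c\,U_j)\cdot\nabla_zG_j\,dx+\int F\cdot\nabla(U_jG_j)\,dx .
\end{align*}
By \eqref{eq:Gj}, the first term in the last line is $(\sqrt c\,U_j,\eta_\tau\psi)$. Summing over $j$ and using \eqref{eq:Uj}, we obtain
\begin{equation}\label{eq:ident}
\sum_j(f_j,G_j\psi)=(\sqrt c,\eta_\tau\psi)+\sum_j\mathcal E_j,\qquad\mathcal E_j=\int F\cdot\nabla(U_jG_j)\,dx .
\end{equation}
As $c$ is Lipschitz, $(\sqrt c,\eta_\tau\psi)$ differs from $\int_T\sqrt{c(z_0,t)}\,\psi\,a\,dt$ by $O(\tau^{-1})$. It remains to estimate the errors $\mathcal E_j$.

Put $V_j=U_j/e_j$ and $W_j=e^{-iy_j^\perp\cdot Z}V_j$. Since $F$ and $V_j$ are real, \eqref{eq:asym} gives
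\[
|\mathcal E_j|\leq\Big|\int hF\cdot\nabla W_j\,dx\Big|+\int|F|\Big(|V_j|\big(|\nabla h|+|\nabla r_j|\big)+|r_j||\nabla V_j|\Big)dx .
\]
By \eqref{eq:rem}, the functions $\nabla h$ and $\nabla r_j$ have norm $O(\tau^{-1}\log\tau)$ in $L^1(B_6)$. The function $r_j$ has norm $O(\tau^{-2}\log\tau)$ in $L^1(B_6)$ and $O(\tau^{-1})$ in $L^2(B_6)$. So Lemma \ref{l:point} bounds the second integral by $C\tau^{-7/4}\log\tau\,\|U_j\|_{y_j}$. By the Cauchy--Schwarz inequality and \eqref{eq:Uj}, these integrals add up to at most $C\tau^{-5/4}\log\tau\,J(\mathbf f)^{1/2}$.

For the first integral, note that $\|hF\|_{L^2(B_6\times T)}\lesssim\tau^{-1}\sqrt{\log\tau}$. Since $\|\nabla v\|\lesssim\|L_0^{1/2}v\|$, there is a single $\Theta\in L^2$, independent of $j$, such that $\|\Theta\|\lesssim\tau^{-1}\sqrt{\log\tau}$ and
\[
\int hF\cdot\nabla v\,dx=\sum_m\int_{\R^2}\rho\,\hat v_m\,\overline{\hat\Theta_m}\,d\xi\qquad\text{for all }v\in H^1(\cC).
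\]
The Fourier transform of $W_j$ is that of $V_j$ evaluated at $\xi+y_j^\perp$, up to a constant of modulus one. Hence, by the Cauchy--Schwarz inequality and the definition \eqref{eq:norm},
\[
\sum_j\Big|\int hF\cdot\nabla W_j\,dx\Big|\leq\Big(\sum_j\|U_j\|_{y_j}^2\Big)^{1/2}\Big(\sum_m\int_{\R^2}\sum_j\frac{\rho^2}{(|q_j|+\tau)^2}\,|\hat\Theta_m|^2\,d\xi\Big)^{1/2}.
\]
By \eqref{eq:Uj} and Lemma \ref{l:avg}, this is at most $C\tau^{-1}\sqrt{\log\tau}\,J(\mathbf f)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rec}]
On the collar $|\bar y_jZ|\geq1$, so $\sum_j(f_j^*,G_j\psi)=\int_Tm_\tau(z_0,t)\psi\,a\,dt$. Apply Proposition \ref{p:err} with the bound $J(\mathbf f^*)\lesssim\tau^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $(z_0,t_0)\in\Omega$ and $\delta=\tau^{-1/(2n+5)}$. Choose $\psi_\tau\geq0$ on $T$, vanishing for $|t-t_0|\geq\delta$, with $\int_T\psi_\tau a\,dt=1$ and $\|\psi_\tau\|_{H^1(T)}\lesssim\delta^{-n/2}$. A normalized bump function will do, because $T$ is Lipschitz. Then
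\begin{equation}\label{eq:bump}
\Big|\int_T\sqrt{c(z_0,t)}\,\psi_\tau a\,dt-\sqrt{c(z_0,t_0)}\Big|\lesssim\delta,\qquad\tau^{-1/4}\sqrt{\log\tau}\,\|\psi_\tau\|_{H^1(T)}\lesssim\delta .
\end{equation}
So Theorem \ref{t:rec} gives, uniformly in $\Omega$,
\[
\sqrt{c(z_0,t_0)}=\int_Tm_\tau(z_0,t)\psi_\tau(t)\,a(t)\,dt+O(\tau^{-1/(2n+5)}).
\]
The integral is computed from $\Lambda_\sigma$ by the appendix, Lemma \ref{l:data}, Theorem \ref{t:ls} and \eqref{eq:formula}. This proves uniqueness and reconstruction.

We turn to \eqref{eq:stab}, using the given background $\sigma_0$ in Section 2. Write $L_1,L_2$ for the operators associated with $c_1,c_2$. By Lemma \ref{l:ratio}, $|c_1-c_2|\lesssim\varepsilon$ on $\Sigma$. By \eqref{eq:ext}, the same bound holds on $\cC\setminus\Omega$.

Let $\mathbf f$ be the family \eqref{eq:fj} for $c_1$. Its potentials $U_j=\chi w_j$ vanish for $|z|\geq4$. Let $U_j'$ solve $L_2U_j'=f_j$ in $B_8\times T$ and vanish on $\partial B_8\times T$. Let $\tilde U_j$ be equal to $U_j$ outside $\Omega$, and in $\Omega$ to the solution of \eqref{eq:cond} for $\sigma_2$ with the same trace. For $v\in H^1(B_8\times T)$ vanishing on $\partial B_8\times T$, identity \eqref{eq:data} gives
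\[
\int\sigma_2\nabla(\tilde U_j-U_j')\cdot\nabla v\,dx=\int_{\cC\setminus\Omega}(\sigma_2-\sigma_1)\nabla U_j\cdot\nabla v\,dx+\big\langle(\Lambda_{\sigma_2}-\Lambda_{\sigma_1})(U_j|_\Sigma),v|_\Sigma\big\rangle .
\]
Taking $v=\tilde U_j-U_j'$, we find that $\|\tilde U_j-U_j'\|_{H^1}\lesssim\varepsilon\|U_j\|_{H^1}\lesssim\varepsilon\|f_j\|$.

Choose $\chi'\in C_c^\infty(B_6)$ equal to $1$ on $B_5$, and put
\[
f_j'=L_2(\chi'U_j')=f_j+[L_2,\chi']U_j' .
\]
Since $\tilde U_j=0$ on the support of $\nabla\chi'$, we have $\|f_j'-f_j\|\lesssim\varepsilon\|f_j\|\lesssim\varepsilon e^{C\tau}$. Uniqueness for the Dirichlet problem gives $\sum_jU_j'=\chi$, so the family $\mathbf f'$ is admissible for $c_2$. Also $J(\mathbf f')^{1/2}\lesssim\tau^{3/4}+\varepsilon e^{C\tau}$, and $|G_j|\lesssim e^{C\tau}$ on $B_6$.

Apply Proposition \ref{p:err} to $(c_1,\mathbf f)$ and to $(c_2,\mathbf f')$ with $\psi=\psi_\tau$, and subtract. With \eqref{eq:bump} this yields
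\[
\big|\sqrt{c_1(z_0,t_0)}-\sqrt{c_2(z_0,t_0)}\big|\lesssim\tau^{-1/(2n+5)}+\varepsilon e^{C_1\tau}.
\]
For small $\varepsilon$, take for $\tau$ the largest multiple of $8$ not exceeding $|\log\varepsilon|/(2C_1)$. For the remaining $\varepsilon<1/2$, \eqref{eq:stab} follows from \eqref{eq:class}.
\end{proof}

\section{Appendix. Recovering the Conductivity at the Boundary}

We use voltages which concentrate at a point, as in Kohn and Vogelius \cite{KV1}, Brown \cite{Br2}, and the appendix of \cite{GZ}. Since our conductivities are neither continuous nor isotropic, we include the proofs. The first lemma applies in both cases of Theorem \ref{t:main}.

\begin{lemma}\label{l:ratio}
Let $x_0\in\Sigma$, and let $f_r\in H^{1/2}(\Sigma)$ be nonzero and vanish for $|x-x_0|>r$. Then
\[
c(x_0)=\lim_{r\to0}\frac{\langle\Lambda_{c\sigma_0}f_r,f_r\rangle}{\langle\Lambda_{\sigma_0}f_r,f_r\rangle}.
\]
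Consequently $\|c_1-c_2\|_{L^\infty(\Sigma)}\lesssim\|\Lambda_{c_1\sigma_0}-\Lambda_{c_2\sigma_0}\|$.
\end{lemma}

\begin{proof}
Let $u\in H^1(\Omega)$ have trace $f_r$ on $\Sigma$. For small $r$ it vanishes on a fixed portion of $\Sigma$. The inequalities of Poincar\'e and Hardy, the latter because $n\geq3$, give
\begin{equation}\label{eq:hardy}
\|u\|_{H^1(\Omega)}^2+\int_\Omega\frac{u^2}{|x-x_0|^2}\,dx\lesssim\int_\Omega|\nabla u|^2dx .
\end{equation}
Let $\omega$ equal $1$ for $|x-x_0|\leq r$ and $0$ for $|x-x_0|\geq\sqrt r$, and be affine in $\log|x-x_0|$ in between. Then $|\nabla\omega|\leq2/(|x-x_0||\log r|)$. The function $\omega u$ has the same trace as $u$. By \eqref{eq:hardy}, its energy for either conductivity is at most $1+C/|\log r|$ times that of $u$.

Thus both minima change by a factor $1+o(1)$ when they are restricted to functions supported in $\{|x-x_0|\leq\sqrt r\}$. On this set $c=c(x_0)+O(\sqrt r)$, which proves the formula. The last assertion follows because \eqref{eq:hardy} also gives $\|f_r\|_{H^{1/2}(\Sigma)}^2\lesssim\langle\Lambda_{\sigma_0}f_r,f_r\rangle$.
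\end{proof}

In a cylinder every layer reaches the lateral boundary, so the background can be read there.

\begin{lemma}\label{l:back}
In case (b) there is a point $z_*\in\partial D$, depending only on $D$, such that $\sigma(z_*,t)$ can be recovered from $\Lambda_\sigma$ for almost every $t\in T$.
\end{lemma}

\begin{proof}
Rigid motions in $z$ preserve the form \eqref{eq:back}. So we may suppose that $z_*=0$ and that $D=\{z_1>g(z_2)\}$ near $0$, where $g$ is Lipschitz, $g(0)=0$, and $0$ is a Lebesgue point of $g'$ with value $g_0$. The bi-Lipschitz map
\[
\Phi(z,t)=(z_1-g(z_2)+g_0z_2,\ z_2,\ t)
\]
takes $\Omega$ locally to the half-space $\Pi=\{z_1>g_0z_2\}$. Let $t_*\in T$ be a Lebesgue point of $\sigma_0$, and put $x_*=(0,t_*)$. The differential of $\Phi$ has approximate limit $I$ at $x_*$. Hence, after the change of variables $x\mapsto(\Phi(x)-x_*)/r$, the conductivities $\sigma_r$ are uniformly elliptic and converge locally in measure on $\Pi$ to the constant matrix
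\[
\sigma_*=\sigma(z_*,t_*)=\operatorname{diag}(a_*I_2,b_*).
\]

For real $f\in C_c^\infty(\partial\Pi)$ let $f_r(x)=f((\Phi(x)-x_*)/r)$ on $\Sigma$, extended by zero. We claim that
\begin{equation}\label{eq:blow}
\lim_{r\to0}r^{2-n}\langle\Lambda_\sigma f_r,f_r\rangle=Q(f):=\min\Big\{\int_\Pi\sigma_*\nabla u\cdot\nabla u\,dx:\ u|_{\partial\Pi}=f\Big\},
\end{equation}
the minimum being over all $u$ with $\nabla u\in L^2(\Pi)$. This minimum is approached by compactly supported functions. Using these as competitors shows that the upper limit is at most $Q(f)$.

In particular the rescaled solutions $u_r$ have bounded energies. Along a subsequence of any sequence $r\to0$, they converge weakly in $H^1$ of bounded subsets of $\Pi$ to a function $u$ with trace $f$. On such subsets $\sigma_r^{1/2}\nabla u_r$ converges weakly in $L^2$ to $\sigma_*^{1/2}\nabla u$. Lower semicontinuity shows that the lower limit is at least $Q(f)$, and \eqref{eq:blow} follows.

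Let $\xi\in\R$ be dual to arclength along the line $\{z_1=g_0z_2\}$, and let $\zeta\in\R^{n-2}$ be dual to $t$. Solving the constant coefficient problem in $\Pi$ gives
\[
Q(f)=\int\big(a_*^2\xi^2+a_*b_*\zeta\cdot\zeta\big)^{1/2}\,|\hat f(\xi,\zeta)|^2\,d\xi\,d\zeta .
\]
Knowing $Q(f)$ for all $f$, we know this symbol, and hence $a_*$ and $b_*$.
\end{proof}

\end{document}
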